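\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{The improving problem}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}

\title{Sharp $\ell^p$-improving estimates for the discrete spherical averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the order of magnitude of the $\ell^p(\ZZ^d)\to\ell^r(\ZZ^d)$ norm of the average over the lattice points of a sphere, for all exponents and all $d\ge5$. In particular, the scale-free $\ell^p\to\ell^{p'}$ inequality holds exactly when $\frac{d+2}{d}\le p\le2$. The earlier estimates of Hughes and of Kesler and Lacey stop at $p=\frac{d+1}{d-1}$. At the endpoint a point mass is extremal up to a constant independent of both the radius and the dimension. The proof combines a circle method whose losses are only exponential in $d$, in the manner of Mirek, Szarek and Wr\'obel, with an incidence count on lower-dimensional spheres.
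\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
For $t\in\sqrt\NN$ let $S_t:=\{x\in\ZZ^d:|x|=t\}$ and
\[
\mathcal A_tf(x):=\frac1{|S_t|}\sum_{y\in S_t}f(x-y),\qquad x\in\ZZ^d.
\]
We write $\|\mathcal A_t\|_{p\to r}$ for the norm from $\ell^p(\ZZ^d)$ to $\ell^r(\ZZ^d)$, where $1\le p\le r\le\infty$. Testing on the indicator of a ball shows that the best one can hope for is the \emph{scale-free} estimate
\begin{equation}\label{eq:free}
\|\mathcal A_t\|_{p\to r}\lesssim_d t^{-d(1/p-1/r)},\qquad t\in\sqrt\NN.
\end{equation}
Our main result is the endpoint case of this estimate, with a dimension-free constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $C>0$ such that for all $d\ge5$ and $t\in\sqrt\NN$, with $p=\frac{d+2}d$,
\[
|S_t|^{-1/p}\le\|\mathcal A_t\|_{p\to p'}\le C\,|S_t|^{-1/p}.
\]
\end{theorem}

It settles the following problem, which comes from the papers of Hughes \cite{Hu} and of Kesler and Lacey \cite{KL}.

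\begin{question}
At what rate does $\|\mathcal A_t\|_{p\to r}$ decay as $t\to\infty$? In particular, for which exponents does \eqref{eq:free} hold?
\end{question}

\begin{theorem}\label{thm:all}
Let $d\ge5$, $t\in\sqrt\NN$ and $1\le p\le r\le\infty$. Then
\begin{equation}\label{eq:all}
\|\mathcal A_t\|_{p\to r}\simeq_d t^{-d(1/p-1/r)}+t^{-(d-2)/r'}+t^{-(d-2)/p}.
\end{equation}
Thus \eqref{eq:free} holds if and only if $(\frac1p,\frac1r)$ lies in the closed triangle with vertices $(0,0)$, $(1,1)$ and $(\frac d{d+2},\frac2{d+2})$. If $d=4$ and $4\nmid t^2$, then \eqref{eq:all} holds up to factors $C_\eps t^\eps$ for every $\eps>0$.
\end{theorem}

Some comments on these theorems and on earlier work follow.

\begin{enumerate}
\item[1.] Hughes \cite{Hu} proved \eqref{eq:free} for $r=p'$ and $\frac{d+1}{d-1}\le p\le2$ with a loss of $t^\eps$. Kesler and Lacey \cite{KL} removed the loss for $p>\frac d{d-2}$. For $\frac{d+1}{d-1}<p\le\frac d{d-2}$ they replaced it by a constant depending on the number of prime factors of $t^2$. They also observed that $p\ge\frac{d+2}d$ is necessary. To our knowledge the range $\frac{d+2}d\le p<\frac{d+1}{d-1}$ was open in every dimension $d\ge4$, even with a loss of $t^\eps$. At $p=\frac{d+2}d$, interpolation of the earlier bounds misses the truth by a factor $t^{2/(d+2)+\eps}$.

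\item[2.] The exponent $\frac{d+1}{d-1}$ comes from the error term $t^{(d-1)/2+\eps}$ in Kloosterman's form of the circle method. Reaching $\frac{d+2}d$ along the same lines would require square root cancellation, that is, an error $t^{(d-2)/2+\eps}$. We prove no new bound for exponential sums. Instead we show that the sets which the known bounds cannot handle have many incidences, and we treat these sets geometrically.

\item[3.] For $d=4$ some restriction on $t$ is needed, since $|S_t|=24$ for $t=2,4,8,\ldots$. We do not remove the factor $t^\eps$ in this dimension, and we make no claim for $d=3$.

\item[4.] Sharp improving estimates for the discrete paraboloid are due to Dasu, Demeter and Langowski \cite{DDL}. Scale-free estimates for Birch--Magyar averages appear in \cite{BCSS}. The maximal function $\sup_t|\mathcal A_tf|$ was treated by Magyar, Stein and Wainger \cite{MSW} and by Ionescu \cite{Io}. Dimension-free maximal inequalities for discrete balls and spheres were proved for dyadic radii in \cite{BMSW,MSzW}, and recently for all radii in \cite{HNW,JS}.
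\end{enumerate}

For the dimension-free constant we draw on the paper of Mirek, Szarek and Wr\'obel \cite{MSzW}, which does not discuss improving estimates. We now describe what we take from it and from other sources.

\begin{enumerate}
\item[1.] The idea of \cite{MSzW} is to run the circle method with losses of the form $C^d$ only, and to leave the threshold for the denominators free, so that the decay $q^{-d/2}$ of the Gauss sums absorbs these losses. We follow this plan in Section \ref{sec:large}, choosing the threshold according to the sets on which $\mathcal A_t$ is tested. A plain Gaussian weight is exponentially large inside the sphere, which we cannot afford, so we replace it by the weight \eqref{eq:W}.

\item[2.] Where the circle method does not apply, \cite{MSzW}, following \cite{BMSW}, passes to spheres of lower dimension. Our argument is similar in this respect, but our spheres are intersections of translates of $S_t$ rather than coordinate sections. The count is of K\H{o}v\'ari--S\'os--Tur\'an type, with degenerate configurations sorted by dimension as in the work of Apfelbaum and Sharir \cite{AS}. Incidence bounds and sections of lattice spheres were used for discrete restriction by Bourgain and Demeter \cite{BD}.

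\item[3.] In a fixed dimension we use a decomposition like that of Ionescu \cite{Io}. We control Ramanujan sums through high moments, an idea of Bourgain \cite{Bo} which Kesler, Lacey and Mena \cite{KLM} applied to spherical averages.
\end{enumerate}

\subsection{Improving estimates in the continuous setting}
By theorems of Littman \cite{Li} and Strichartz \cite{St}, the average over the unit sphere maps $L^p(\RR^d)$ to $L^r(\RR^d)$ exactly when $(\frac1p,\frac1r)$ lies in the closed triangle with vertices $(0,0)$, $(1,1)$ and $(\frac d{d+1},\frac1{d+1})$. Theorem \ref{thm:all} is the discrete counterpart. The third vertex moves because $S_t$ has density $t^{-2}$ in the ball, whereas a shell of unit thickness has density $t^{-1}$.

\subsection{Outline of the methods and proofs}
Put $\la:=t^2$ and, as in \cite{MSzW}, $\ka:=t/\sqrt d$. For finite sets $E,F\subset\ZZ^d$ let
\[
I:=|\{(x,y)\in E\times F:|x-y|=t\}|,\qquad P:=|E||F|,\qquad\delta:=I/P.
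\]
We always assume that $I>0$. We also set
\[
K:=\delta\ka^2,\qquad\Delta:=\delta^{(d-2)/2},\qquad X:=\delta^{(d+2)/2}P\ka^{2-d}.
\]
Thus $\delta\le1$ is the density of the incidence graph, and $K\le\ka^2$. For $\ka\ge1$, the restricted weak-type form of Theorem \ref{thm:main} says that $X\le C^d$. We prove this bound with enough decay to sum over level sets. The notation $\lesssim^d$ allows a factor $C^d$.

\begin{theorem}\label{thm:inc}
There is an absolute constant $d_0$ such that the following holds whenever $K\ge1$ and $\eps>0$.
\begin{enumerate}
\item[1.] Low density, large dimension. If $d\ge d_0$, then
\begin{equation}\label{eq:large}
X\lesssim^dK^{-1}+\ka^2\Delta.
\end{equation}
\item[2.] Low density, fixed dimension. If $d\ge5$, then
\begin{equation}\label{eq:fixed}
X\lesssim_{d,\eps}K^{-1/20}+\ka^{1+\eps}\Delta.
\end{equation}
If $d=4$, then $X\lesssim_\eps\ka^\eps(1+\ka\Delta)$.
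\item[3.] High density. If $d\ge5$ and $\Delta\ge\ka^{-9/8}$, or if $d\ge d_0$ and $\Delta\ge\ka^{-5/2}$, then
\begin{equation}\label{eq:dense}
X\lesssim^d\Delta+\ka^{-1/2}.
\end{equation}
If $d=4$ and $\Delta\ge\ka^{-1}$, then $X\lesssim_\eps\ka^\eps$.
\end{enumerate}
\end{theorem}

Section \ref{sec:count} collects counting lemmas. The three parts of Theorem \ref{thm:inc} are proved in Sections \ref{sec:large}, \ref{sec:fixed} and \ref{sec:dense}, and Theorems \ref{thm:main} and \ref{thm:all} are deduced in Section \ref{sec:end}. Apart from classical facts we quote two results, Propositions \ref{prop:Ma} and \ref{prop:Do}. The second is needed only for $d\in\{4,5\}$.

\section{Notation}

\subsection{Asymptotic notation}
Constants in $\lesssim$ and $\simeq$ are absolute unless subscripts or the text indicate otherwise. Following \cite{MSzW}, $A\lesssim^dB$ means $A\le C^dB$ with $C$ independent of $d$. In an estimate containing $\eps>0$ the constants may depend on $\eps$.

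\subsection{Fourier transforms}
We write $e(z):=e^{2\pi iz}$ and $\hat f(\xi):=\sum_xf(x)e(x\cdot\xi)$ for $\xi\in\TT^d$. The Fourier transform on $\RR^d$ is $\mathcal F$, and $\mu$ is the normalized surface measure on the unit sphere, so that $|\mathcal F\mu(\eta)|\lesssim_d(1+|\eta|)^{-(d-1)/2}$. For a kernel $T$ we put
\[
\langle T\rangle:=\sum_{x\in E,\ y\in F}T(x-y).
\]
Then $I=\langle\mathbf 1_{S_t}\rangle$ and $|\langle T\rangle|\le\|\hat T\|_\infty P^{1/2}\le\|T\|_1P^{1/2}$.

\subsection{Arithmetic and geometric notation}
\begin{enumerate}
\item[1.] For $x\in\ZZ^d$ we write $m=m(x):=|x|^2-\la$. A \emph{$j$-flat} is an affine subspace of $\RR^d$ of dimension $j$.

\item[2.] For $(a,q)=1$ and $b\in\ZZ^d$ let
\[
G(a/q;b):=q^{-d}\sum_{n\in(\ZZ/q\ZZ)^d}e\Big(\frac{a|n|^2+b\cdot n}q\Big),\qquad
\mathcal K_q(b):=\sum_{a\in(\ZZ/q\ZZ)^*}e\Big(-\frac{a\la}q\Big)G(a/q;b).
\]
The classical bound $|G(a/q;b)|\le(2/q)^{d/2}$ gives $|\mathcal K_q(b)|\le2^{d/2}q^{1-d/2}$.

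\item[3.] Let $\tau_H(n)$ be the number of positive divisors of $n$ not exceeding $H$. The Ramanujan sum $c_q(n):=\sum_{a\in(\ZZ/q\ZZ)^*}e(an/q)$ satisfies $|c_q(n)|\le(q,n)$. Hence, for $H\ge1$,
\begin{equation}\label{eq:ram}
\sum_{q\le H}\frac{|c_q(n)|}q\le\min\{H,\ \tau_H(n)(1+\log H)\}.
\end{equation}
\end{enumerate}

\section{Lattice points, sections and divisors}\label{sec:count}

\subsection{Lattice points on spheres and their sections}
Let $s_j$ be the largest number of points of $S_t$ in a $j$-flat. Clearly $s_0\le1$, $s_1\le2$ and $s_d=|S_t|$. The bound for $s_2$ below is well known, see \cite{BR}. We include the proof because we need it uniformly in $d$.

\begin{lemma}\label{lem:count}
Let $d\ge4$. If $\ka<1$, then $|S_t|\lesssim^d1$. If $\ka\ge1$, then
\begin{equation}\label{eq:sec}
s_j\lesssim^d\ka^{j-2+\eps},\qquad2\le j\le d,
\end{equation}
and for $d\ge5$ we have $\ka^{d-2}\lesssim|S_t|\lesssim^d\ka^{d-2}$.
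\end{lemma}

\begin{proof}
For $\ka\ge1$ and $0\le j\le d$,
\begin{equation}\label{eq:ball}
|\{z\in\ZZ^j:|z|\le\ka\sqrt d\}|\le e^d\Big(\sum_{n\in\ZZ}e^{-n^2/\ka^2}\Big)^j\le e^d(3\ka)^j.
\end{equation}
The case $\ka=1$ gives the first claim.

A positive integer $n$ has $\simeq n^{3/2}$ representations as a sum of five squares. Together with \eqref{eq:ball} for $j=d-5$, this gives $|S_t|\lesssim^d\ka^{d-2}$. If we choose $d-5$ coordinates freely in $[-\ka,\ka]$, the squares of the other five must add up to an integer that is at least $5\ka^2$. Hence $|S_t|\gtrsim\ka^{d-5}\ka^3$.

Suppose that a $2$-flat contains three points of $S_t$. They are not collinear, so the direction of the flat is spanned by orthogonal integer vectors $v,w$ with $|v|\lesssim t$ and $|w|\lesssim t^3$. A point $x$ of the flat is determined by $x\cdot v$ and $x\cdot w$. For those $x$ that lie in $S_t$, the number
\[
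(|w|^2\,x\cdot v)^2+|v|^2|w|^2(x\cdot w)^2
\]
is a fixed positive integer $n\lesssim t^{16}$. In an imaginary quadratic field the number of algebraic integers of norm $n$ is at most six times the number of divisors of $n$. Thus $s_2\lesssim t^\eps\lesssim^d\ka^\eps$.

Finally, a $j$-flat is parametrized by some $j$ of the coordinates. Fixing $j-2$ of them leaves a $2$-flat, so \eqref{eq:ball} gives \eqref{eq:sec}.
\end{proof}

Since $X=\Delta\ka^{2-d}I^2/P$, for every $\gamma>0$ we have the implication
\begin{equation}\label{eq:conv}
I\le\gamma\,\ka^{d-2}P^{1/2}\quad\Longrightarrow\quad X\le\gamma^2K^{(d-2)/2}.
\end{equation}
In particular, for $\ka\ge1$ and $d\ge5$ the trivial bound $I\le|S_t|P^{1/2}$ yields
\begin{equation}\label{eq:triv}
X\lesssim^dK^{(d-2)/2}.
\end{equation}
For $d=4$ the same holds with an extra factor $\ka^\eps$.

\subsection{Points for which $m(x)$ has many small divisors}

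\begin{lemma}\label{lem:div}
Let $k\ge d\ge4$ be integers, let $H\ge2$ and $\Lambda\ge1$, and set
\[
D:=\max_{1\le n\le H^{3k}}\tau_H(n),\qquad\mathcal B:=\{x\in\ZZ^d\setminus S_t:\tau_H(m(x))>\Lambda D\}.
\]
Then for every $R\ge t$,
\[
|\{x\in\mathcal B:|x|\le R\}|\lesssim^d(R/\sqrt d)^d(k\log H)^2\Lambda^{-k}.
\]
\end{lemma}

\begin{proof}
Put $M:=R/\sqrt d$. If $M<H^k$, then $|m(x)|\le dH^{2k}\le H^{3k}$ for $|x|\le R$, and the set is empty.

Suppose that $M\ge H^k$, and let $g\le H^k$ be a positive integer. The cubes $gz+[0,g)^d$, $z\in\ZZ^d$, that meet the ball of radius $R$ lie in the ball of radius $2R$. So there are $\lesssim^d(M/g)^d$ of them. By orthogonality, the number of lattice points with $g\mid m(x)$ in each cube is
\[
g^{d-1}\sum_{q\mid g}\mathcal K_q(0)\lesssim^dg^{d-1}(1+\log g).
\]
We expand the $k$-th power of $\tau_H$ and sort the $k$-tuples of divisors by their least common multiple $g$. This gives
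\[
\sum_{|x|\le R}\tau_H(m(x))^k\lesssim^dM^d\sum_{g\le H^k}\tau_H(g)^k\,\frac{1+\log g}g\lesssim M^dD^k(k\log H)^2.
\]
Chebyshev's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:inc}: large-dimension estimate \eqref{eq:large}}\label{sec:large}

\subsection{A circle method with exponential losses}
For $x\in\ZZ^d$ put $v:=m(x)/\la\ge-1$ and
\begin{equation}\label{eq:W}
W(x):=\big(e^{-v}(1+\sin v)\big)^d.
\end{equation}
Then $W=1$ on $S_t$, and $0\le W\le1$ everywhere. Indeed, $1+\sin v\le1+v\le e^v$ for $v\ge0$, while for $-1\le v\le0$,
\[
1+\sin v\le1+v+|v|^3/6\le1+v+v^2/2+v^3/6\le e^v.
\]

\begin{proposition}\label{prop:dec}
Let $d\ge5$ and $1\le H\le\ka/2$. Then $\mathbf 1_{S_t}=L+T$, where
\begin{equation}\label{eq:LT}
|L(x)|\le2\ka^{-2}H\,W(x)\sum_{q\le H}\frac{|c_q(m)|}q,\qquad\|\hat T\|_\infty\lesssim^d\ka^{d-2}H^{2-d/2}.
\end{equation}
\end{proposition}

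\begin{proof}
We have $\mathbf 1_{S_t}(x)=W(x)\int_\TT e(\theta m)\,d\theta$. Let $L$ be the contribution of the arcs $|\theta-a/q|\le H/(q\ka^2)$ with $q\le H$ and $(a,q)=1$, and let $T$ be the rest. The arcs are disjoint because $2H^2<\ka^2$. Summing over $a$ gives the bound for $L$.

Let $\Theta(\theta,\zeta):=\sum_{n\in\ZZ}e^{-n^2/\ka^2}e(\theta n^2+\zeta n)$. Suppose that $\theta=a/q+\beta$ with $(a,q)=1$, $q\le\ka$ and $|\beta|\le2/(q\ka)$. Put $z:=\ka^{-2}-2\pi i\beta$, so that $\operatorname{Re}(1/z)\gtrsim q^2$. Poisson summation in residue classes modulo $q$ and the one-dimensional Gauss sum bound give
\begin{equation}\label{eq:theta}
|\Theta(\theta,\zeta)|\lesssim(q|z|)^{-1/2}\sum_{b\in\ZZ}e^{-\pi^2(\zeta-b/q)^2\operatorname{Re}(1/z)}\lesssim\ka\big(q(1+\ka^2|\beta|)\big)^{-1/2}.
\end{equation}
Expanding $(1+\sin v)^d$ in exponentials, we obtain
\[
W(x)=e^{-|x|^2/\ka^2}\sum_{|j|\le d}w_j\,e(\beta_j|x|^2),\qquad\sum_j|w_j|\le(2e)^d,\qquad|\beta_j|=\frac{|j|}{2\pi\la}\le\frac1{6\ka^2}.
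\]
We apply \eqref{eq:theta} in each coordinate. For $q\le\ka$ and $|\beta|\le1/(q\ka)$ this shows that
\[
\sup_{\xi\in\TT^d}\Big|\sum_xW(x)e(\theta m+x\cdot\xi)\Big|\lesssim^d\ka^d\big(q(1+\ka^2|\beta|)\big)^{-d/2}.
\]
By Dirichlet's principle every $\theta$ has such an approximation, and outside our arcs $q(1+\ka^2|\beta|)>H$. Therefore
\[
\|\hat T\|_\infty\lesssim^d\ka^{d-2}\sum_{q\ge1}q\int_{\max\{1,H/q\}}^\infty(qB)^{-d/2}\,dB\lesssim\ka^{d-2}H^{2-d/2}.\qedhere
\]
\end{proof}

\subsection{All together: proof of \eqref{eq:large}}
If $K\le4$ we use \eqref{eq:triv}. Two ranges remain.

\medskip\noindent{\bf Step 1.} Let $4<K\le e^{3d}$, and take $H:=\sqrt K/2$. By \eqref{eq:LT} and \eqref{eq:ram} we have $|L|\le2\ka^{-2}H^2=\delta/2$. Thus $|\langle L\rangle|\le I/2$, and so
\begin{equation}\label{eq:IH}
I\lesssim^d\ka^{d-2}H^{2-d/2}P^{1/2}.
\end{equation}
Now \eqref{eq:conv} gives $X\lesssim^dK\le e^{6d}K^{-1}$.

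\medskip\noindent{\bf Step 2.} Let $K>e^{3d}$, and take $H:=\min\{K^{11/20},\ka/4\}$. Then $H\ge\sqrt K/4\ge e^d$. We show that \eqref{eq:IH} still holds.

Apply Lemma \ref{lem:div} with $k=20d$ and $\Lambda=H^{1/20}$. An integer $n\le H^{60d}$ has $O(\log^2H)$ prime factors $\varpi$, because $d\le\log H$. By Rankin's trick,
\[
\tau_H(n)\le H^{2/3}\prod_{\varpi\mid n}(1-\varpi^{-2/3})^{-1}\le H^{2/3}\exp\big(C(\log H)^{2/3}\big)\lesssim H^{7/10}.
\]
Hence $\Lambda D\lesssim H^{3/4}$. We now split $L$ into three parts.

On $S_t$ we have $|L|\le2\ka^{-2}H^2\le1/4$, so this part contributes at most $I/4$.

Outside $S_t\cup\mathcal B$ we have $|L|\lesssim\ka^{-2}H^{7/4}\log H\lesssim\delta K^{-1/40}$. This is at most $\delta/4$ if $d_0$ is large, so this part also contributes at most $I/4$.

On $\mathcal B$ we use Lemma \ref{lem:div} with $R=t\sqrt{j+1}$, $j\ge0$. Since $W(x)\le(2e)^de^{-dj}$ for $|x|^2\ge j\la$, we obtain
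\[
\|L\mathbf 1_{\mathcal B}\|_1\lesssim^d\ka^{d-2}H^{2-d}(20d\log H)^2\sum_{j\ge0}(j+1)^{d/2}e^{-dj}\lesssim^d\ka^{d-2}H^{2-d/2}.
\]

This proves \eqref{eq:IH}, and \eqref{eq:conv} gives $X\lesssim^dK^{(d-2)/2}H^{4-d}$. If $H=K^{11/20}$, the right side equals $K^{(24-d)/20}$, which is at most $K^{-1}$ for $d\ge44$. If $H=\ka/4$, it is $\lesssim^d\ka^2\Delta$.\qed

\section{Proof of Theorem \ref{thm:inc}: fixed-dimension estimate \eqref{eq:fixed}}\label{sec:fixed}

In this section $d\ge4$, and all constants may depend on $d$ and $\eps$.

\subsection{Preparatory estimates}
Let $\psi$ be a smooth function supported in $[-\frac14,\frac14]^d$ and equal to $1$ on $[-\frac18,\frac18]^d$. Put $\gamma_d:=\pi^{d/2}/\Gamma(d/2)$. We quote Magyar's approximation formula, together with the Weil--Sali\'e bound in the form used there.

\begin{proposition}[\cite{Ma}]\label{prop:Ma}
Uniformly in $\xi\in\TT^d$,
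\[
\hat{\mathbf 1}_{S_t}(\xi)=\gamma_dt^{d-2}\sum_{q\le t}\sum_{b\in\ZZ^d}\mathcal K_q(b)\,\psi(q\xi-b)\,\mathcal F\mu\big(t(\xi-b/q)\big)+O(t^{(d-1)/2+\eps}).
\]
Moreover, if $q=2^\nu q_1$ with $q_1$ odd, then $|\mathcal K_q(b)|\lesssim q^{-(d-1)/2+\eps}\,2^{\nu/2}(\la,q_1)^{1/2}$.
\end{proposition}

By the divisor bound $\sum_{q_1\le Q}(\la,q_1)^{1/2}\lesssim Qt^\eps$. Consequently,
\begin{equation}\label{eq:weil}
\sum_{Q\le q<2Q}\sup_b|\mathcal K_q(b)|\lesssim t^\eps Q^{-(d-3)/2},\qquad1\le Q\le t.
\end{equation}

Fix a smooth radial function $\chi$ supported in $\{|\eta|\le2\}$ and equal to $1$ on $\{|\eta|\le1\}$. For $1\le H\le t/16$ we now define $L$ and $T:=\mathbf 1_{S_t}-L$ by
\[
\hat L(\xi):=\gamma_dt^{d-2}\sum_{q\le H}\sum_{b\in\ZZ^d}\mathcal K_q(b)\,\chi\big(t(q\xi-b)/H\big)\,\mathcal F\mu\big(t(\xi-b/q)\big).
\]

\begin{lemma}\label{lem:fixed}
Let $t>16$. Then
\begin{align}
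|L(x)|&\lesssim t^{-2}H\,(1+|x|/t)^{-d-1}\sum_{q\le H}\frac{|c_q(m)|}q,\label{eq:L2}\\
\|\hat T\|_\infty&\lesssim t^{d-2+\eps}H^{-(d-3)/2}.\label{eq:Ta}
\end{align}
If $d\ge5$, there is a function $\Phi\ge0$ with $\|\Phi\|_{L^s(\TT^d)}\lesssim_st^{-d/s}$ for all $s>d+1$, such that
\begin{equation}\label{eq:Tb}
|\hat T(\xi)|\lesssim t^{d-2}\big(H^{2-d/2}\Phi(\xi)+t^{-1/8}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $B\ge1$ define $\mu_B$ by $\mathcal F\mu_B=\chi(\cdot/B)\mathcal F\mu$. This is $\mu$ smoothed at scale $1/B$, so $|\mu_B(z)|\lesssim B(1+|z|)^{-d-1}$. We have $\sum_{b\bmod q}\mathcal K_q(b)e(-b\cdot x/q)=c_q(m)$. Fourier inversion therefore gives
\[
L(x)=\gamma_dt^{-2}\sum_{q\le H}c_q(m)\,\mu_{H/q}(x/t),
\]
and \eqref{eq:L2} follows.

Fix $\xi$. For each $q$ at most one $b$ contributes to $\hat T(\xi)$. For this $b$ put $B_q:=\max\{1,t|\xi-b/q|\}$. If $qB_q\le H$, both cutoffs equal $1$ and the term cancels. Thus
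\begin{equation}\label{eq:Tpt}
t^{2-d}|\hat T(\xi)|\lesssim\sum_{q\le t,\ qB_q>H}|\mathcal K_q(b)|\,B_q^{-(d-1)/2}+t^{-(d-3)/2+\eps}.
\end{equation}
In this sum $B_q\ge\max\{1,H/q\}$, so \eqref{eq:weil} gives \eqref{eq:Ta}.

For \eqref{eq:Tb} we use only $|\mathcal K_q(b)|\lesssim q^{1-d/2}$. The terms of \eqref{eq:Tpt} with $qB_q>t^{1/4}$ contribute $O(t^{(4-d)/8})=O(t^{-1/8})$. In the other terms $q\le t^{1/4}$ and $|\xi-b/q|\le t^{-3/4}$, so all the points $b/q$ coincide. Let $n$ be the least common denominator of this point, and let $B$ be the common value of $B_q$. These terms add up to at most a constant times
\[
B^{-(d-1)/2}\sum_{n\mid q,\ q>H/B}q^{1-d/2}\lesssim B^{-(d-1)/2}\,n^{-1}(H/B)^{2-d/2}=H^{2-d/2}\,n^{-1}B^{-3/2}.
\]
Set $\Phi(\xi):=n^{-1}B^{-3/2}$, or $\Phi(\xi):=0$ if there are no such terms. For $s>d+1$,
\[
\int_{\TT^d}\Phi^s\le\sum_{n\ge1}n^{d-s}\int_{\RR^d}\max\{1,t|\eta|\}^{-3s/2}\,d\eta\lesssim_st^{-d}.\qedhere
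\]
\end{proof}

\subsection{All together: proof of \eqref{eq:fixed}}
We may assume that $\eps$ is small. By \eqref{eq:triv} we may also assume that $K$, and hence $t$, is large in terms of $d$ and $\eps$. Take $H:=\min\{K^{1-2\eps},ct\}$ with a small $c=c(d)>0$. Apply Lemma \ref{lem:div} with $\Lambda=H^{\eps/3}$ and $k=\lceil9d/\eps\rceil$. The divisor bound gives $D\lesssim H^{\eps/3}$.

We use \eqref{eq:L2} and \eqref{eq:ram}. On $S_t$ we have $|L|\lesssim t^{-2}H^2$, which is at most $1/4$ by the choice of $c$. Outside $S_t\cup\mathcal B$ we have $|L|\lesssim t^{-2}H^{1+\eps}\lesssim\delta K^{-\eps}$, which is at most $\delta/4$. Lemma \ref{lem:div} with $R=2^jt$, $j\ge0$, gives $\|L\mathbf 1_{\mathcal B}\|_1\lesssim t^{d-2}H^{-d}$. Hence
\begin{equation}\label{eq:IT}
I\lesssim|\langle T\rangle|+t^{d-2}H^{-d}P^{1/2}.
\end{equation}
By \eqref{eq:Ta} and \eqref{eq:conv},
\[
X\lesssim t^{2\eps}K^{(d-2)/2}H^{3-d}\lesssim t^{O(\eps)}\big(K^{(4-d)/2}+t\Delta\big).
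\]
Since $\eps$ is arbitrary, this proves the claim for $d=4$. It also proves \eqref{eq:fixed} when $d\ge5$ and $K\ge t^{1/(4d)}$.

It remains to treat $d\ge5$ and $K<t^{1/(4d)}$, where we cannot afford a factor $t^\eps$. Now $H=K^{1-2\eps}$, and both $t^{-1/8}$ and $H^{-d}$ are at most $K^{-d/2}$. By the H\"older and Hausdorff--Young inequalities,
\[
\int_{\TT^d}\Phi\,|\hat{\mathbf 1}_E||\hat{\mathbf 1}_F|\le\|\Phi\|_s\|\hat{\mathbf 1}_E\|_{2s'}\|\hat{\mathbf 1}_F\|_{2s'}\lesssim_st^{-d/s}P^{\frac12+\frac1{2s}}.
\]
Put $\rho:=Pt^{-2d}$. Then \eqref{eq:IT} and \eqref{eq:Tb} yield
\[
K\rho^{1/2}\lesssim_sH^{2-d/2}\rho^{1/(2s)}+K^{-d/2}.
\]
It follows that $\rho\lesssim_sK^{-\sigma}+K^{-d-2}$, where $\sigma:=\frac s{s-1}\big(d-2-2\eps(d-4)\big)$. As $s\to d+1$ and $\eps\to0$,
\[
\sigma-\frac{d+2}2\ \longrightarrow\ \frac{d^2-4d-4}{2d}\ge\frac1{10}.
\]
For suitable $s$ and small $\eps$ we conclude that $X\simeq K^{(d+2)/2}\rho\lesssim K^{-1/20}$.\qed

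\section{Proof of Theorem \ref{thm:inc}: high-density estimate \eqref{eq:dense}}\label{sec:dense}

\subsection{Passing to lower-dimensional spheres}

\begin{lemma}\label{lem:slice}
Let $d\ge4$. There is $j\in\{0,\ldots,d-2\}$ such that
\begin{equation}\label{eq:E}
\delta^{j+1}|E|\lesssim^ds_{d-j}.
\end{equation}
If $j\le d-3$, then in addition $\delta|F|\le4s_j$.
\end{lemma}

\begin{proof}
For $x\in E$ let $F_x:=F\cap(x+S_t)$. The points $x$ with $|F_x|\ge\delta|F|/2$ carry at least $I/2$ incidences. For such $x$ let $j(x)$ be the least $j\le d-3$ for which some $j$-flat contains at least half of $F_x$. Put $j(x):=d-2$ if there is no such $j$. Choose $j$ so that the set $E'$ of these points with $j(x)=j$ carries at least $I/(2d)$ incidences. If $j\le d-3$, any $x\in E'$ gives $\delta|F|/4\le|F_x|/2\le s_j$.

We count the tuples $(x,y_0,\ldots,y_j)$ with $x\in E'$ and affinely independent $y_0,\ldots,y_j\in F_x$. A flat of dimension less than $j$ contains less than half of $F_x$. Choosing the $y_i$ one at a time, we see that the number of tuples is at least
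\[
\sum_{x\in E'}2^{-j}|F_x|^{j+1}\ge\Big(\frac{\delta|F|}4\Big)^j\,\frac{\delta|E||F|}{2d}.
\]
On the other hand, fix $y_0,\ldots,y_j$. Then $x\in y_0+S_t$, and the differences of the equations $|x-y_i|^2=\la$ confine $x$ to a $(d-j)$-flat. So there are at most $|F|^{j+1}s_{d-j}$ tuples. Comparing the two counts gives \eqref{eq:E}.
\end{proof}

In the two lowest dimensions we also need the following special case of Do's theorem on semialgebraic graphs.

\begin{proposition}[\cite{Do}]\label{prop:Do}
Let $E,F\subset\RR^d$ be finite. If the graph $\{(x,y)\in E\times F:|x-y|=t\}$ contains no complete bipartite graph with $u$ vertices on each side, then
\[
I\lesssim_{d,\eps}u\,\big(P^{\frac d{d+1}+\eps}+|E|^{1+\eps}+|F|^{1+\eps}\big).
\]
\end{proposition}

\subsection{All together: proof of \eqref{eq:dense}}
By symmetry we assume that $|F|\le|E|$. Let $j$ be as in Lemma \ref{lem:slice}. If $j\le d-3$, we multiply the two bounds of that lemma and apply Lemma \ref{lem:count}. This gives
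\begin{equation}\label{eq:cases}
X\lesssim^d
\begin{cases}
\Delta,&j=0,\\
\ka^{-1+\eps},&j=1,\\
\ka^{-2+\eps}\,\delta^{d/2-1-j},&2\le j\le d-3,
\end{cases}
\end{equation}
with an extra factor $\ka^\eps$ in the first line if $d=4$. For every $j$, the inequality $P\le|E|^2$ and \eqref{eq:E} give
\begin{equation}\label{eq:square}
X\lesssim^d\ka^{d-2-2j+\eps}\,\delta^{d/2-1-2j}\le\ka^{d-2-2j+\eps}\Delta^{-3}.
\end{equation}
For $d\ge5$ we take $\eps=1/8$ in these bounds. The cases $j\le1$ are then settled, also for $d=4$, so let $j\ge2$.

\medskip\noindent{\bf Step 1.} Suppose that $d\ge d_0$ and $\Delta\ge\ka^{-5/2}$. If $j\le\frac23(d-2)$, then \eqref{eq:cases} gives $X\lesssim^d\ka^{-2+\eps}\Delta^{-1/3}\le\ka^{-1}$. Otherwise \eqref{eq:square} gives $X\lesssim^d\ka^{8-(d-2)/3}\le\ka^{-1}$, since $d_0\ge44$.

\medskip\noindent{\bf Step 2.} Suppose that $d\ge5$ and $\Delta\ge\ka^{-9/8}$. If $j\le d-3$, then \eqref{eq:cases} gives $X\lesssim^d\ka^{-2+\eps}\Delta^{-1}\le\ka^{-3/4}$. If $j=d-2$ and $d\ge6$, then \eqref{eq:square} gives $X\lesssim^d\ka^{-4+\eps+27/8}=\ka^{-1/2}$.

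\medskip\noindent{\bf Step 3.} The remaining case is $j=d-2$ with $d\in\{4,5\}$. Here $\eps>0$ is again arbitrary. Suppose that $E_1\times F_1$ is a complete bipartite subgraph. Then $(x-x')\cdot(y-y')=0$ for all $x,x'\in E_1$ and $y,y'\in F_1$. As $d\le5$, one of the two sets lies in a $2$-flat, and so it has at most $s_2$ points. Thus Proposition \ref{prop:Do} applies with $u=s_2+1\lesssim\ka^\eps$.

Since $K\ge1$, we have $P\le\delta^{-2}|S_t|^2\lesssim\ka^{2d+1}$. Therefore
\[
\delta P\lesssim\ka^\eps\big(P^{d/(d+1)}+|E|\big).
\]
If the first term dominates, then $\delta^{d+1}P\lesssim\ka^{O(\eps)}$. If the second dominates, then $\delta|F|\lesssim\ka^\eps$, and \eqref{eq:E} gives $\delta^dP\lesssim\ka^{O(\eps)}$. In both cases
\[
X\lesssim\ka^{2-d+O(\eps)}\,\delta^{-d/2}.
\]
For $d=5$ our hypothesis reads $\delta\ge\ka^{-3/4}$, so $X\lesssim\ka^{-1}$. For $d=4$ it reads $\delta\ge\ka^{-1}$, so $X\lesssim\ka^{O(\eps)}$. This completes the proof of Theorem \ref{thm:inc}.\qed

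\section{Proofs of Theorems \ref{thm:main} and \ref{thm:all}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $p'=\frac{d+2}2$. A point mass gives the lower bound. For the upper bound we must show that
\begin{equation}\label{eq:goal}
\sum_{x,y}\mathbf 1_{S_t}(x-y)f(x)g(y)\lesssim|S_t|^{1/p'}\|f\|_p\|g\|_p
\end{equation}
for finitely supported $f,g\ge0$. Young's inequality gives this with $|S_t|^{2/p'}$ in place of $|S_t|^{1/p'}$. That suffices when $\ka<1$, because then $|S_t|^{1/p'}\lesssim1$ by Lemma \ref{lem:count}. So let $\ka\ge1$.

\medskip\noindent{\bf Step 1.} Put $\eta:=1/20$. We claim that for all $E$ and $F$,
\begin{equation}\label{eq:decay}
X\lesssim^d\delta^\eta+\min\{K,K^{-1}\}^\eta.
\end{equation}
For $K<1$ this follows from \eqref{eq:triv}. Let $K\ge1$, and note that $\ka^{-1/10}\le K^{-\eta}$. If $d\ge d_0$, we use \eqref{eq:large} when $\Delta<\ka^{-5/2}$ and \eqref{eq:dense} otherwise. For the finitely many $d<d_0$, we use \eqref{eq:fixed} with $\eps=1/40$ when $\Delta<\ka^{-9/8}$ and \eqref{eq:dense} otherwise.

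\medskip\noindent{\bf Step 2.} We express this decay in terms of $P$. By \eqref{eq:decay}, $X\lesssim^de^{-\eta|\log Y|}$ for $Y=\delta$ or for $Y=K$. In particular $X\lesssim^d1$, and so $X\lesssim^de^{-|\log X|}$. The number $Z:=XY^{-p'}$ equals $P\ka^{2-d}$ if $Y=\delta$, and $P\ka^{-2d}$ if $Y=K$. It satisfies $|\log Z|\le|\log X|+p'|\log Y|$. The geometric mean of our two bounds for $X$ therefore gives
\[
X\lesssim^d\Omega(P):=\omega(P\ka^{2-d})+\omega(P\ka^{-2d}),\qquad\omega(z):=\exp\Big(-\frac{\eta|\log z|}{d+2}\Big).
\]
Now $I=(X\ka^{d-2})^{1/p'}P^{1/p}$, and the root of order $p'$ turns $C^d$ into an absolute constant. By Lemma \ref{lem:count},
\begin{equation}\label{eq:rest}
I\lesssim|S_t|^{1/p'}\,\Omega(P)^{1/p'}P^{1/p}.
\end{equation}

\medskip\noindent{\bf Step 3.} Enumerate $\ZZ^d$ so that $f$ is non-increasing. For $i\ge0$ let $E_i$ consist of the points with index in $[2^i,2^{i+1})$, and put $a_i:=2^{i/p}\max_{E_i}f$. Then $\sum_ia_i^p\le2\|f\|_p^p$. Define $F_j$ and $b_j$ from $g$ in the same way. By \eqref{eq:rest} and Young's inequality on $\ZZ$, the left side of \eqref{eq:goal} is at most an absolute constant times
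\[
|S_t|^{1/p'}\sum_{i,j\ge0}a_ib_j\,\Omega(2^{i+j})^{1/p'}\lesssim|S_t|^{1/p'}\|f\|_p\|g\|_p\Big(\sum_{n\in\ZZ}\Omega(2^n)^{1/2}\Big)^{2/p'}.
\]
The last sum is $O(d)$, and $d^{2/p'}\lesssim1$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $d\ge5$, so that $|S_t|\simeq_dt^{d-2}$. If $f$ is the indicator of $\{|x|\le2t\}$, then $\mathcal A_tf=1$ on $\{|x|\le t\}$. This gives the first term of \eqref{eq:all} as a lower bound. A point mass gives the second term, and duality gives the third.

At the point $V:=(\frac d{d+2},\frac2{d+2})$ the three terms coincide, and the upper bound there is Theorem \ref{thm:main}. At $(0,0)$ and $(1,1)$ the norm is $1$, and at $(1,0)$ it is $|S_t|^{-1}$. We apply the Riesz--Thorin theorem on the three triangles with vertices
\[
\{V,(0,0),(1,1)\},\qquad\{V,(1,1),(1,0)\},\qquad\{V,(0,0),(1,0)\}.
\]
On these it bounds the norm by the first, second and third term of \eqref{eq:all}, respectively. The triangles cover the region $p\le r$, and the first term is the largest exactly on the first triangle.

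Finally let $d=4$ and $4\nmid\la$. Jacobi's formula gives $t^2\lesssim|S_t|\lesssim t^{2+\eps}$, and we may assume that $\ka\ge1$. By \eqref{eq:triv} and parts 2 and 3 of Theorem \ref{thm:inc}, we have $X\lesssim t^\eps\min\{K,1\}$. Since $K\le t^2$, it follows that $t^{-3\eps}X\lesssim\min\{K,K^{-1}\}^\eps$ for $0<\eps\le1$. Steps 2 and 3 above, with $\eta=\eps$, now give the estimate at $V$ up to a factor $t^{O(\eps)}$. The lower bounds and the interpolation are unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} R. Apfelbaum, M. Sharir, \textit{Large complete bipartite graphs in incidence graphs of points and hyperplanes}, SIAM J. Discrete Math. {\bf 21} (2007), 707--725.

\bibitem{BCSS} A. Bhojak, S.S. Choudhary, S. Samanta, S. Shrivastava, \textit{Sparse bounds for discrete maximal functions associated with Birch--Magyar averages}, arXiv:2412.06348.

\bibitem{Bo} J. Bourgain, \textit{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. {\bf 3} (1993), 107--156.

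\bibitem{BD} J. Bourgain, C. Demeter, \textit{New bounds for the discrete Fourier restriction to the sphere in 4D and 5D}, Int. Math. Res. Not. (2015), 3150--3184.

\bibitem{BMSW} J. Bourgain, M. Mirek, E.M. Stein, B. Wr\'obel, \textit{On discrete Hardy--Littlewood maximal functions over the balls in $\ZZ^d$: dimension-free estimates}, Lecture Notes in Math. 2256, arXiv:1812.00154.

\bibitem{BR} J. Bourgain, Z. Rudnick, \textit{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. {\bf 22} (2012), 878--937.

\bibitem{DDL} S. Dasu, C. Demeter, B. Langowski, \textit{Sharp $\ell^p$-improving estimates for the discrete paraboloid}, arXiv:2002.11758.

\bibitem{Do} T. Do, \textit{Representation complexities of semialgebraic graphs}, SIAM J. Discrete Math. {\bf 33} (2019), 1864--1877.

\bibitem{HNW} M. Hormozi, J. Niksi\'nski, B. Wr\'obel, \textit{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

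\bibitem{Hu} K. Hughes, \textit{$\ell^p$-improving for discrete spherical averages}, Ann. H. Lebesgue {\bf 3} (2020), 959--980.

\bibitem{Io} A.D. Ionescu, \textit{An endpoint estimate for the discrete spherical maximal function}, Proc. Amer. Math. Soc. {\bf 132} (2004), 1411--1417.

\bibitem{JS} K. Jin, Q. Su, \textit{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

\bibitem{KL} R. Kesler, M. Lacey, \textit{$\ell^p$-improving inequalities for discrete spherical averages}, Anal. Math. {\bf 46} (2020), 85--95.

\bibitem{KLM} R. Kesler, M. Lacey, D. Mena, \textit{Lacunary discrete spherical maximal functions}, New York J. Math. {\bf 25} (2019), 541--557.

\bibitem{Li} W. Littman, \textit{$L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. {\bf 23} (1973), 479--481.

\bibitem{Ma} \'A. Magyar, \textit{On the distribution of lattice points on spheres and level surfaces of polynomials}, J. Number Theory {\bf 122} (2007), 69--83.

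\bibitem{MSW} \'A. Magyar, E.M. Stein, S. Wainger, \textit{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. {\bf 155} (2002), 189--208.

\bibitem{MSzW} M. Mirek, T.Z. Szarek, B. Wr\'obel, \textit{Dimension-free estimates for the discrete spherical maximal functions}, Int. Math. Res. Not. (2024), arXiv:2012.14509.

\bibitem{St} R.S. Strichartz, \textit{Convolutions with kernels having singularities on a sphere}, Trans. Amer. Math. Soc. {\bf 148} (1970), 461--471.

\end{thebibliography}
\end{document}
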